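\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\bbC{\mathbb{C}}
\def\bbP{\mathbb{P}}
\def\bbQ{\mathbb{Q}}
\def\bbR{\mathbb{R}}
\def\bbZ{\mathbb{Z}}
\def\calB{\mathcal{B}}
\def\calH{\mathcal{H}}
\def\calO{\mathcal{O}}
\def\calP{\mathcal{P}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Tr{\operatorname{Tr}}
\def\sgn{\operatorname{sgn}}
\def\ord{\operatorname{ord}}
\def\Vol{\operatorname{Vol}}
\def\rmcr{\operatorname{cr}}

\begin{document}

\title[Dilogarithm identities and Borel classes]{Infinite reducibility of dilogarithm identities\\ and boundedness of Borel classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

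\begin{abstract}
We prove that every functional equation of the dilogarithm with algebraic arguments is a geometrically convergent series of pentagon identities. We also compute the $\ell^1$-seminorm on the Bloch group of $\bbC$. In higher weights we prove that all Borel classes of degree at least three are bounded. In the stable range, products of their Galois conjugates cut out exactly the homology classes of $\GL_N(\bbC)$ of seminorm zero. As a consequence we obtain Dupont's conjecture: every real continuous cohomology class of a connected semisimple Lie group with finite center is bounded.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Nak21}, Nakanishi attached a \emph{dilogarithm identity} (DI) to each loop in a cluster scattering diagram, and he derived these identities from possibly infinitely many instances of the pentagon identity. Behind his theorem stands the \emph{reducibility problem} \cite{Zag07}: does every functional equation of the dilogarithm follow from the pentagon identity?

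If the arguments are rational functions, then finitely many pentagons suffice. This is due to Wojtkowiak \cite{Woj96} for one variable, and to de Jeu \cite{dJ20}, building on \cite{Sus91}, for several. If the arguments are \emph{algebraic} functions, the problem becomes the rigidity conjecture for the Bloch group, which is open. Such arguments arise naturally in cluster theory, when a sequence of mutations is periodic only on a subvariety.

We solve the infinite version of the problem for all algebraic arguments. The infinite sums in \cite{Nak21} converge degree by degree in a power series ring. On a general variety we use absolute convergence of the coefficients instead. This is the natural condition because the Bloch--Wigner function $D$ is \emph{bounded}, so that an absolutely convergent series of pentagon identities is again a true identity. We prove the converse. Every DI, minus its value at a point, can be written as
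\begin{align*}
R_0+\tfrac12R_1+\tfrac14R_2+\cdots,
\end{align*}
where each $R_j$ is a combination of boundedly many pentagons with bounded coefficients, and all arguments lie in the original function field. This is the first main result (Theorem \ref{thm:reduce} and Corollary \ref{cor:DI}). It leads to an exact formula for the distance from an arbitrary element of the Bloch group of $\bbC$ to the reducible ones (Theorem \ref{thm:norm}).

Two facts are at work here. The dilogarithm is bounded, and every bounded solution of the pentagon identity is constant on families of cycles. We show that both persist in all weights. In weight $n$ the role of $D$ is played by the \emph{Borel cocycle} of degree $2n-1$ on $\GL_N(\bbC)$, and the role of the pentagon by its $(2n+1)$-term cocycle relation. The second main result (Theorem \ref{thm:bounded}) says that this cocycle is bounded for all $n\geq2$ and all $N$. It implies the conjecture of Dupont \cite{Dup79} on the boundedness of continuous cohomology, for every connected semisimple Lie group with finite center (Corollary \ref{cor:Dupont}). The third main result (Theorem \ref{thm:null}) determines, in the stable range, which cycles of the discrete group $\GL_N(\bbC)$ are $\ell^1$-limits of combinations of cocycle relations. We end with examples from elliptic curves, mutations, and hyperbolic polyhedra.

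Some comments on scope and on earlier work are in order.

(i). We do not prove that finitely many pentagons suffice. The rigidity conjecture predicts that a certain group vanishes. We prove that its $\ell^1$-seminorm vanishes, which complements the unique divisibility proved in \cite{Lev89,MS91}. Passing through a Jacobian is the method of Suslin's rigidity theorem \cite{Sus83}. He plays divisibility against torsion, and we play linear growth against boundedness.

(ii). Bloch \cite{Blo00} showed that the measurable solutions of the pentagon identity on $\bbC$ are the multiples of $D$. We assume no measurability. The number field step in Theorem \ref{thm:norm} is the smearing argument of Gromov and Thurston \cite{Gro82,Thu79}. For bounded cohomology over number fields, see \cite{Mon10,BM19}.

(iii). The Borel classes were known to be bounded for $n=2,3$, through their expressions by the dilogarithm and the trilogarithm \cite{Blo00,Gon95,BBI18}. Dupont's conjecture is the surjectivity half of a problem of Monod \cite{Mon06}. It was known for characteristic classes \cite{Gro82,Buc07}, for Hermitian groups \cite{HO12}, and in degrees close to the top \cite{LW19}. We know of no earlier proof in general. The cocycle that we estimate is essentially that of Hamida \cite{Ham00}. Convergence of individual integrals of this kind over graph simplices is proved in \cite{Bro21}; what we need is a bound uniform in the simplex.

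\section{Pentagons and Bloch groups}

All fields have characteristic zero, and all Bloch groups have rational coefficients.

\subsection{Reducibility}
For a field $F$, let $F^\flat=F\setminus\{0,1\}$, and let $\bbQ[F^\flat]$ be the vector space with basis $[x]$ ($x\in F^\flat$). We set $[0]=[1]=[\infty]=0$. Normalize the cross-ratio by $\rmcr(0,\infty,1,x)=x$. A \emph{pentagon} is an element $\sum_{i=0}^4(-1)^i[\rmcr(z_0,\dots,\widehat{z_i},\dots,z_4)]$ with distinct $z_i\in\bbP^1(F)$. Equivalently, it has the form
\begin{align}
R(x,y)=[x]-[y]+\Bigl[\frac yx\Bigr]-\Bigl[\frac{1-x^{-1}}{1-y^{-1}}\Bigr]+\Bigl[\frac{1-x}{1-y}\Bigr]
\end{align}
with distinct $x,y\in F^\flat$.

\begin{defn}[Reducibility]
An element $\xi\in\bbQ[F^\flat]$ is \emph{reducible} if it is a finite $\bbQ$-linear combination of pentagons over $F$. It is \emph{infinitely reducible} if $\xi=\sum_{l=1}^\infty a_lR(x_l,y_l)$ coefficientwise, where $a_l\in\bbQ$ and $\sum_l|a_l|<\infty$.
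\end{defn}

We write $\xi\equiv\xi'$ if $\xi-\xi'$ is reducible, and we denote the quotient space by $\calP(F)$. It carries the seminorm
\begin{align}
\|\xi\|=\inf\Bigl\{\sum_i|c_i| \Bigm| \xi\equiv\sum_ic_i[x_i]\Bigr\}.
\end{align}
Allowing real coefficients does not change the infimum, because rational solutions of a finite rational linear system are dense among the real ones. We say that a linear combination has \emph{size at most $C$} if both the number of its terms and the sum of the absolute values of its coefficients are at most $C$.

The Rogers and Bloch--Wigner dilogarithms are
\begin{align*}
L(x)&=\mathrm{Li}_2(x)+\tfrac12\log x\log(1-x),\\
D(x)&=\operatorname{Im}\mathrm{Li}_2(x)+\arg(1-x)\log|x|.
\end{align*}
Extended linearly, $D$ vanishes on pentagons over $\bbC$. The maximum of $|D|$ is $v_3=D(e^{\pi i/3})$.

\subsection{Bloch group}
Define $\partial:\bbQ[F^\flat]\to\bigwedge^2(F^\times\otimes\bbQ)$ by $\partial[x]=x\wedge(1-x)$. We call $\xi$ a \emph{cycle} if $\partial\xi=0$. Pentagons are cycles, and the classes of cycles form the \emph{Bloch group} $\calB(F)\subset\calP(F)$. By \cite{Sus91} it is naturally isomorphic to $K_3^{\mathrm{ind}}(F)\otimes\bbQ$. We use the following known facts.

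\begin{thm}
\label{thm:known}
(a) {\rm(\cite[\S1]{Sus91})}. The elements $[x]+[x^{-1}]$ and $[x]+[1-x]$ are reducible. Hence the class of $[\rmcr(z_0,\dots,z_3)]$ is alternating in the $z_i$.

(b) {\rm(\cite[Cor.~5.6]{Sus91}, \cite[\S3]{dJ20})}. The map $\calB(F)\to\calB(F(t))$ is bijective.

(c) {\rm(\cite{Lev89,MS91})}. For a finite Galois extension $F'/F$, the map $\calB(F)\to\calB(F')^{\mathrm{Gal}(F'/F)}$ is bijective.

(d) {\rm(\cite{Bor74,Bor77,Blo00})}. For a number field $K$, the functionals $\xi\mapsto D(\tau\xi)$, with $\tau:K\to\bbC$, separate the points of $\calB(K)\otimes\bbR$.
\end{thm}

By (c) and the injectivity of $F^\times\otimes\bbQ\to\overline F{}^\times\otimes\bbQ$, the map $\calP(F)\to\calP(\overline F)$ is injective.

\subsection{Families and places}
Let $S$ be a variety over a field $k$. A \emph{family} $\eta$ on $S$ consists of a finite partition of $S$ into irreducible locally closed subvarieties $U$, and on each $U$ an expression $\sum_ic_i[f_i]$ with $c_i\in\bbQ$ and $f_i,1-f_i\in\calO(U)^\times$. It has a value $\eta(s)\in\bbQ[K^\flat]$ at each point $s\in S(K)$, for each field $K\supset k$. These values have bounded size and bounded denominators. After refining partitions, families can be added and pulled back.

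\begin{lem}
\label{lem:uniform}
Suppose that $\eta(s)$ is reducible over $K$ for all $K$ and all $s\in S(K)$. Then there is a constant $C$ such that every $\eta(s)$ is a combination of pentagons over $K$ of size at most $C$.
\end{lem}
\begin{proof}
At the generic point of a member $U$ of the partition, write $\eta=\sum_la_lR(x_l,y_l)$. This equality can be evaluated on the dense open subset of $U$ where all $x_l$, $y_l$, $1-x_l$, $1-y_l$, $x_l-y_l$ are units. Apply Noetherian induction to the complement.
\end{proof}

For a place $p:F\to K\cup\{\infty\}$, we set $p[x]=[p(x)]$.

\begin{lem}
\label{lem:place}
The image under $p$ of a pentagon is a combination of pentagons over $K$ whose size is bounded by an absolute constant. In particular, $p$ induces a map $\calP(F)\to\calP(K)$.
\end{lem}
\begin{proof}
If all five cross-ratios are sent to $\{0,1,\infty\}$, the image is zero. Otherwise, after a projective transformation, four of the points $z_i$ have distinct images. If the fifth image differs from these four, we get a pentagon. If not, three terms vanish, and the other two cancel modulo the relations in Theorem \ref{thm:known} (a). These two-term elements are values of finitely many families on $\bbP^1_\bbQ\setminus\{0,1,\infty\}$, so Lemma \ref{lem:uniform} applies.
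\end{proof}

\section{Infinite reducibility of DIs}

\subsection{Values of a cycle on divisors}
Let $X$ be a smooth projective geometrically connected curve over $k$, and let $\xi=\sum_ic_i[x_i]$ be a cycle over $k(X)$. For an algebraically closed field $\Omega\supset k$ and $Q\in X(\Omega)$, put $\xi(Q)=\sum_ic_i[x_i(Q)]$. This is again a cycle. Indeed, choose a local parameter at $Q$. Taking leading coefficients is a homomorphism $\Omega(X)^\times\to\Omega^\times$, and it sends $\partial[x]$ to $\partial[x(Q)]$.

We extend $\xi(Q)$ additively to divisors. If a divisor $E$ is rational over a field $K\supset k$, then the class of $\xi(E)$ lies in $\calB(K)$ by Theorem \ref{thm:known} (c). The next lemma is the form that Abel's theorem takes here.

\begin{lem}[cf.~\cite{Sus83}]
\label{lem:Abel}
The class of $\xi(E)$ in $\calB(\Omega)$ depends only on the linear equivalence class of $E$.
\end{lem}
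\begin{proof}
Let $f\in\Omega(X)$ be nonconstant, and let $F'$ be a Galois closure of $\Omega(X)/\Omega(f)$. Put $\theta=\sum_\tau\tau\xi$, where $\tau$ runs over the $\Omega(f)$-embeddings of $\Omega(X)$ into $F'$. The class of $\theta$ is Galois invariant, so it lies in $\calB(\Omega)$ by Theorem \ref{thm:known} (b) and (c).

For $a\in\bbP^1(\Omega)$, choose a place $p$ of $F'$ over $\Omega$ with $p(f)=a$. The places $p\circ\tau$ are the points of the divisor $f^*(a)$, counted with multiplicity. Thus $\xi(f^*(a))=p\theta$. Since the class of $\theta$ lies in $\calB(\Omega)$, Lemma \ref{lem:place} shows that the class of $p\theta$ does not depend on $a$. Take $a=0$ and $a=\infty$.
\end{proof}

Let $S=\mathrm{Sym}^nX$. Its $K$-points are the effective $K$-rational divisors of degree $n$.

\begin{lem}
\label{lem:family}
There is a family $\eta$ on $S$ such that $\eta(E)$ represents the class $\xi(E)\in\calB(K)$ for every $K\supset k$ and every $E\in S(K)$.
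\end{lem}
\begin{proof}
By Noetherian induction, it suffices to define $\eta$ on a dense open subset of a given irreducible closed subvariety $T\subset S$. Let $E_T$ be the generic point of $T$. Represent $\xi(E_T)$ by $\sum_ld_l[f_l]$ with $f_l\in k(T)^\flat$. Choose a nonempty affine open set $U\subset T$ on which all $f_l$ and $1-f_l$ are units.

For $E\in U(K)$, extend the evaluation map $\calO(U)\to K$ to a place $p$ from $\overline{k(T)}$ to $\overline K$. Since $X$ is proper, $p$ specializes the geometric points of $E_T$ to those of $E$. It does so compatibly with the morphisms $x_i:X\to\bbP^1$. Lemma \ref{lem:place} gives $\sum_ld_l[f_l(E)]\equiv\xi(E)$ over $\overline K$, and therefore the two classes agree in $\calP(K)$.
\end{proof}

\subsection{Reduction by repeated doubling}
We can now prove the first main theorem.

\begin{thm}
\label{thm:reduce}
Let $\xi$ be a cycle over a field $F$, and let $F_0$ be the field of algebraic numbers in $F$. There are a cycle $\xi_0$ over $F_0$ and a constant $C$ with the following properties.

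(a). For every integer $m\geq1$ we have $m(\xi-\xi_0)\equiv\eta_m$, where $\eta_m\in\bbQ[F^\flat]$ has size at most $C$ and denominators at most $C$.

(b). There are combinations $R_0,R_1,\dots$ of pentagons over $F$, each of size at most $C$, such that for all $J\geq0$,
\begin{align}
\label{eq:series}
\xi-\xi_0=\sum_{j=0}^J2^{-j}R_j+2^{-J}\eta_{2^J}.
\end{align}
In particular, $\xi-\xi_0$ is infinitely reducible, and $\|\xi-\xi_0\|=0$.
\end{thm}
\begin{proof}
We may assume that $F$ is generated by the arguments of $\xi$. Choose a transcendence basis $t_1,\dots,t_d$, and let $F_i$ be the algebraic closure of $\bbQ(t_1,\dots,t_i)$ in $F$. Properties (a) and (b) are preserved under finite sums. By induction on $d$, it is therefore enough to prove them with $\xi_0$ replaced by a cycle $\xi'$ over $k=F_{d-1}$.

Write $F=k(X)$, where $X$ is a curve as above, of genus $g$. Choose an effective $k$-rational divisor $O$ of degree $n\geq\max(g,1)$. Let $Q\in X(F)$ be the generic point, so that $\xi(Q)=\xi$. By the Riemann--Roch theorem, for each $m$ there is $E_m\in S(F)$ with
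\begin{align}
E_m\sim m(nQ-O)+O.
\end{align}
With $\eta$ as in Lemma \ref{lem:family}, set
\begin{align}
\xi'=\frac1n\eta(O),\qquad \eta_m=\frac1n\bigl(\eta(E_m)-\eta(O)\bigr).
\end{align}
Lemma \ref{lem:Abel} gives $\eta_m\equiv m(\xi-\xi')$. Since $\eta$ is a family, this proves (a).

The pairs $(E,E')$ with $2E\sim E'+O$ form a closed subvariety of $S\times S$, being a fiber of a morphism to the Jacobian. On this subvariety the family $2\eta(E)-\eta(E')-\eta(O)$ has only reducible values, again by Lemma \ref{lem:Abel}. Every pair $(E_m,E_{2m})$ lies on it. By Lemma \ref{lem:uniform}, the elements $2\eta_m-\eta_{2m}$ are combinations of pentagons of bounded size. Now put
\begin{align}
R_0=\xi-\xi'-\eta_1,\qquad R_j=2\eta_{2^{j-1}}-\eta_{2^j}\quad(j\geq1).
\end{align}
The sum in \eqref{eq:series} telescopes, which proves (b).
\end{proof}

\subsection{Functional equations}
Let $V$ be an irreducible complex variety, and let $\xi=\sum_ic_i[x_i]\in\bbQ[\bbC(V)^\flat]$. Shrink $V$ so that it is smooth and all $x_i$, $1-x_i$ are units on it. Fix a point $q_0\in V$.

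\begin{cor}
\label{cor:DI}
The following conditions are equivalent.

(a). The function $\sum_ic_iD(x_i)$ is constant on $V$.

(b). The element $\xi-\xi(q_0)$ is a cycle.

(c). We have $\xi-\xi(q_0)=\sum_{j\geq0}2^{-j}R_j$, where the $R_j$ are combinations of pentagons over $\bbC(V)$ of bounded size.

(d). For every bounded function $\varphi:\bbC^\flat\to\bbR$ that vanishes on pentagons, the function $\sum_ic_i\varphi(x_i)$ is constant on $V$.

They also hold if some branch of $\sum_ic_iL(x_i)$ is constant on a nonempty open subset of $V$.
\end{cor}
\begin{proof}
The implication (a)$\Rightarrow$(b) is standard, and we recall the argument. The $x_i$ and $1-x_i$ generate a free abelian subgroup of $\bbC(V)^\times/\bbC^\times$. Let $u_1,\dots,u_s$ represent a basis. Their divisors on a smooth projective model of $V$ are linearly independent, so the forms $d\log u_a$ are linearly independent over $\bbC$. Write
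\begin{align}
\label{eq:gamma}
\partial\xi=\sum_{a,b}\gamma_{ab}\,u_a\wedge u_b+\sum_au_a\wedge\kappa_a+\kappa,
\end{align}
where $(\gamma_{ab})$ is skew-symmetric, $\kappa_a\in\bbC^\times\otimes\bbQ$, and $\kappa\in\bigwedge^2(\bbC^\times\otimes\bbQ)$.

Applying $dd^c$ to the identity in (a) gives $\sum_{a,b}\gamma_{ab}\,\overline{d\log u_a}\wedge d\log u_b=0$. Separating holomorphic and antiholomorphic variables, we get $\gamma_{ab}=0$. For the Rogers dilogarithm, differentiate the identity and continue it around a prime divisor $Z$. This gives $\sum_{a,b}\gamma_{ab}\ord_Z(u_a)\,d\log u_b=0$ for all $Z$, so again $\gamma_{ab}=0$.

The tame symbol along $Z$ vanishes on $\partial\xi$. Hence $\sum_a\ord_Z(u_a)\kappa_a=0$ for all $Z$, and so $\kappa_a=0$. Evaluation at $q_0$ shows that $\kappa=\partial(\xi(q_0))$. This is (b).

Assume (b). By Theorem \ref{thm:reduce}, we have $\xi-\xi(q_0)-\xi_0=\sum_j2^{-j}R_j$. Apply a $\bbC$-valued place $p$ of $\bbC(V)$ centered at $q_0$. We obtain $-\xi_0=\sum_j2^{-j}pR_j$. Subtracting and using Lemma \ref{lem:place} gives (c).

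Assume (c), and let $p$ be a $\bbC$-valued place centered at $q\in V$. The function $\varphi\circ p$ is bounded, and it vanishes on pentagons over $\bbC(V)$. Thus it vanishes on $\xi-\xi(q_0)$, which is (d). Finally, (a) is a special case of (d).
\end{proof}

\subsection{Distance to the reducible elements}
For a general cycle, the failure of infinite reducibility can be measured exactly.

\begin{thm}
\label{thm:norm}
For every cycle $\xi$ over $\bbC$,
\begin{align}
\|\xi\|=\frac1{v_3}\max_{\sigma\in\mathrm{Aut}(\bbC)}|D(\sigma\xi)|.
\end{align}
Moreover, $\xi$ is infinitely reducible if and only if this number is zero.
\end{thm}
\begin{proof}
Clearly $|D(\sigma\xi)|\leq v_3\|\xi\|$. Hence neither side changes when $\xi$ is replaced by the cycle $\xi_0$ of Theorem \ref{thm:reduce}. The last assertion then follows from Theorem \ref{thm:known} (d). It remains to prove the upper bound for $\|\xi\|$ when $\xi$ is defined over a totally imaginary number field $k\subset\bbC$. Let $\sigma_1,\dots,\sigma_r$ represent its archimedean places.

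We use the standard map $\beta:H_3(\SL_2(K);\bbR)\to\calB(K)\otimes\bbR$ induced by
\begin{align*}
(g_0,\dots,g_3)\mapsto[\rmcr(g_0\infty,\dots,g_3\infty)],
\end{align*}
where degenerate quadruples are sent to zero \cite{Dup01}. It does not increase $\ell^1$-seminorms. Fix a torsion-free cocompact lattice $\Pi\subset\SL_2(\bbC)$, with quotient manifold $M$. For a suitable orientation we have $D(\beta[M])=\Vol M$. The Gromov--Thurston theorem says that $\|[M]\|=\Vol M/v_3$ \cite{Thu79,Gro82}.

Let $\Gamma$ be the group of elements of norm one in an order of a quaternion division algebra over $k$. If $K\subset\bbC$ is a quadratic extension of $k$ splitting the algebra, then $\Gamma\subset\SL_2(K)$. Extensions of the $\sigma_a$ to $K$ embed $\Gamma$ as a cocompact lattice in $G=\SL_2(\bbC)^r$. A relatively compact Borel fundamental domain defines a left $\Gamma$-equivariant map $\pi:G\to\Gamma$. With the invariant probability measure on $\Gamma\backslash G$, set
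\begin{align}
T(g_0,\dots,g_j)=\int_{\Gamma\backslash G}\bigl(\pi(xg_0),\dots,\pi(xg_j)\bigr)\,dx .
\end{align}
The integrand takes finitely many values modulo $\Gamma$. So $T$ is a chain map, of norm at most one, from the real bar complex of the discrete group $G$ to that of $\Gamma$.

Let $w_a$ be the bounded measurable cocycle $D(\rmcr(g_0\infty,\dots,g_3\infty))$ on the $a$th factor of $G$. Then $w_a\circ T-w_a$ is, up to sign, the coboundary of the $G$-invariant cochain
\begin{align*}
(g_0,g_1,g_2)\mapsto\sum_{i=0}^2(-1)^i\int_{\Gamma\backslash G}w_a\bigl(xg_0,\dots,xg_i,\pi(xg_i),\dots,\pi(xg_2)\bigr)\,dx.
\end{align*}

For $\epsilon\in\{\pm1\}^r$, define $\rho_\epsilon:\Pi\to G$ by taking the inclusion in the factors with $\epsilon_a=1$ and its complex conjugate in the others. Put $\zeta_\epsilon=\beta(T\rho_{\epsilon*}[M])/\Vol M$. Then
\begin{align}
\|\zeta_\epsilon\|\leq1/v_3,\qquad D(\tau\zeta_\epsilon)=\epsilon_a\quad\text{if }\tau|_k=\sigma_a.
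\end{align}
Here we used that the two extensions $\tau$ of $\sigma_a$ give conjugate representations of $\Gamma$, by the Skolem--Noether theorem.

Let $\mu=\max_a|D(\sigma_a\xi)|$. The vector $(D(\sigma_a\xi))_a$ is a convex combination of the vectors $\mu\epsilon$. By Theorem \ref{thm:known} (d), the class of $\xi$ is the same convex combination of the $\mu\zeta_\epsilon$. Therefore $\|\xi\|\leq\mu/v_3$.
\end{proof}

\section{Boundedness and reducibility in higher weights}

In this section group homology has real coefficients, and groups are discrete unless we speak of continuous cohomology. The seminorm $\|z\|$ of a homology class is the infimum of the $\ell^1$-norms of its representatives in the bar complex. Thus $\|z\|=0$ means that a representing cycle is an $\ell^1$-limit of boundaries. A cohomology class is \emph{bounded} if it has a bounded representative. Bounded classes form a subalgebra, and they vanish on classes of seminorm zero.

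\subsection{Borel cocycles}
Let $\calH_N$ be the cone of positive definite Hermitian $N\times N$ matrices. The group $\GL_N(\bbC)$ acts on it by $h\mapsto ghg^*$. For $n\geq2$ and $d=2n-1$, the form
\begin{align}
\omega_n=\Tr\bigl((h^{-1}dh)^{d}\bigr)
\end{align}
is closed and invariant, and $(\sqrt{-1})^{n-1}\omega_n$ is real. For $h_0,\dots,h_d\in\calH_N$, let $[h_0,\dots,h_d]$ be the affine simplex with these vertices, and set
\begin{align}
c_n(h_0,\dots,h_d)=(\sqrt{-1})^{n-1}\int_{[h_0,\dots,h_d]}\omega_n.
\end{align}
This function is continuous and invariant. By Stokes' theorem it satisfies the $(2n+1)$-term relation
\begin{align}
\sum_{i=0}^{2n}(-1)^ic_n(h_0,\dots,\widehat{h_i},\dots,h_{2n})=0.
\end{align}
Putting $h_i=g_ig_i^*$ gives a continuous cocycle of $\GL_N(\bbC)$. Its class $b_n$ corresponds to a nonzero multiple of $\omega_n$ under the van Est isomorphism, so it is the \emph{Borel class} up to normalization. The classes $b_n$ are compatible with increasing $N$, and they are additive under block sums. For $N=n=2$, the function $c_2$ is a multiple of the volume of a hyperbolic tetrahedron, whose limit at ideal vertices is given by $D$.

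\subsection{Boundedness}
The following is the second main theorem.

\begin{thm}
\label{thm:bounded}
For all $n\geq2$ and $N\geq1$, the function $c_n$ is bounded on $\calH_N^{2n}$.
\end{thm}

The plan is to use logarithmic coordinates on the simplex and to control the integrand by the smallest eigenvalue of the Hessian of $\log\det$.

Put $\theta=h^{-1}dh$. For a scalar one-form $\phi$ we have $(\theta+\phi)^2=\theta^2$. Also, $\Tr\theta^{2n-2}=0$ because $n\geq2$. So the pullback of $\omega_n$ by a map into $\calH_N$ is unchanged when the map is multiplied by a positive function. We may therefore compute $c_n$ with the parametrization
\begin{align}
h(s)=h_0+e^{s_1}h_1+\dots+e^{s_d}h_d\qquad(s\in\bbR^d).
\end{align}
Write the pullback of $\omega_n$ as $w(s)\,ds_1\wedge\dots\wedge ds_d$. Let $H(s)$ be the Hessian of $\log\det h(s)$, and let $\lambda(s)$ be its smallest eigenvalue.

\begin{lem}
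\label{lem:pointwise}
We have $\lambda(s)\geq0$ and $|w(s)|\leq d!\,N\,\lambda(s)^{1/2}$.
\end{lem}
\begin{proof}
Fix $s$, put $s_0=0$, and write $h=h(s)$. The matrices
\begin{align*}
X_i=e^{s_i}h^{-1/2}h_ih^{-1/2}\qquad(0\leq i\leq d)
\end{align*}
are positive and sum to the identity. Hence the map
\begin{align*}
W:\bbC^N\to(\bbC^N)^{d+1},\qquad v\mapsto(X_i^{1/2}v)_{i=0}^d
\end{align*}
is an isometry. For $a\in\bbR^d$, put $a_0=0$, and let $\hat a$ act on the $i$th summand by the scalar $a_i$. Define
\begin{align}
A(a)=W^*\hat aW=\sum_ia_iX_i,\qquad E(a)=(1-WW^*)\,\hat aW.
\end{align}
Both have operator norm at most $|a|$. We have $A(a)=h^{-1/2}(\partial_ah)h^{-1/2}$, where $\partial_a$ is the directional derivative, and
\begin{align*}
E(a)^*E(b)=W^*\hat a\hat bW-A(a)A(b).
\end{align*}
Since $\hat a$ and $\hat b$ commute, it follows that
\begin{align}
\label{eq:hess}
\partial_a^2\log\det h&=\Tr\sum_ia_i^2X_i-\Tr A(a)^2=\Tr E(a)^*E(a),\\
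\label{eq:comm}
[A(a),A(b)]&=E(b)^*E(a)-E(a)^*E(b).
\end{align}
In particular $\lambda=\lambda(s)\geq0$.

Choose an oriented orthonormal basis $a^1,\dots,a^d$ of $\bbR^d$ such that $a^1$ is an eigenvector of $H(s)$ for $\lambda$. Put $A_i=A(a^i)$. By \eqref{eq:hess} we have $\|E(a^1)\|\leq\lambda^{1/2}$. Then \eqref{eq:comm} gives
\begin{align}
\label{eq:small}
\|[A_1,A_i]\|\leq2\lambda^{1/2}\qquad(1\leq i\leq d).
\end{align}
Since $d$ is odd, cyclic permutations of $d$ letters are even. We may thus move $A_d$ to the end of each trace:
\begin{align*}
w(s)&=\sum_{\pi\in S_d}\sgn(\pi)\Tr(A_{\pi(1)}\cdots A_{\pi(d)})\\
&=\frac d{2^{n-1}}\sum_{\pi\in S_{d-1}}\sgn(\pi)\Tr\bigl([A_{\pi(1)},A_{\pi(2)}]\cdots[A_{\pi(d-2)},A_{\pi(d-1)}]\,A_d\bigr).
\end{align*}
Each term has $n-1\geq1$ commutators. One of them is estimated by \eqref{eq:small}, and the others have norm at most $2$. The bound follows.
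\end{proof}

\begin{lem}
\label{lem:integral}
The integral $\int_{\bbR^d}\lambda(s)^{1/2}\,ds$ is bounded by a constant depending only on $N$ and $d$.
\end{lem}
\begin{proof}
Write $h_i=g_ig_i^*$ and apply the Cauchy--Binet formula. This gives
\begin{align}
\det h(s)=\sum_\alpha m_\alpha e^{\alpha\cdot s},\qquad m_\alpha>0,
\end{align}
where $\alpha$ runs over a subset of $\{0,\dots,N\}^d$. The numbers $p_\alpha=m_\alpha e^{\alpha\cdot s}/\det h(s)$ form a probability distribution, and $H(s)$ is the covariance matrix of $\alpha$ for this distribution. Let $\tilde\alpha$ be the column vector $(1,\alpha)$. Taking a Schur complement and using the Cauchy--Binet formula again, we find
\begin{align}
\det H(s)=\det\sum_\alpha p_\alpha\tilde\alpha\tilde\alpha^{T}
=\sum_{\{\alpha_0,\dots,\alpha_d\}}\det(\tilde\alpha_0,\dots,\tilde\alpha_d)^2\,p_{\alpha_0}\cdots p_{\alpha_d}.
\end{align}
The last sum is over affinely independent sets. Their number and the determinants are bounded in terms of $N$ and $d$. Since $\lambda^d\leq\det H$, we obtain
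\begin{align}
\label{eq:sum}
\lambda(s)^{1/2}\leq C(N,d)\sum_{\{\alpha_0,\dots,\alpha_d\}}(p_{\alpha_0}\cdots p_{\alpha_d})^{1/(2d)}.
\end{align}

Fix one such set, and put
\begin{align*}
u_i=\log\frac{p_{\alpha_i}}{p_{\alpha_0}}=(\alpha_i-\alpha_0)\cdot s+\log\frac{m_{\alpha_i}}{m_{\alpha_0}}\qquad(1\leq i\leq d).
\end{align*}
The map $s\mapsto u$ is affine, and its determinant is a nonzero integer. Since all $p_\alpha\leq1$, we have $p_{\alpha_i}\leq e^{u_i}$ and $p_{\alpha_0}\leq e^{-u_i}$. Hence $p_{\alpha_0}\cdots p_{\alpha_d}\leq e^{-\max_i|u_i|}$. So the integral of each summand in \eqref{eq:sum} is at most
\begin{align*}
\int_{\bbR^d}\exp\Bigl(-\frac1{2d}\max_i|u_i|\Bigr)\,du.
\end{align*}
This is finite, and it does not depend on the $m_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
We have $|c_n(h_0,\dots,h_d)|\leq\int_{\bbR^d}|w(s)|\,ds$. Apply Lemmas \ref{lem:pointwise} and \ref{lem:integral}.
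\end{proof}

\begin{cor}[Dupont's conjecture]
\label{cor:Dupont}
Let $G$ be a connected semisimple Lie group with finite center. Every class in the continuous cohomology $H^*_c(G;\bbR)$ is represented by a bounded continuous cocycle.
\end{cor}
\begin{proof}
We may use complex coefficients. Dividing by the center and the compact factors does not change $H^*_c$, so we may assume that $G$ is adjoint without compact factors. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition, with involution $\vartheta$ and maximal compact subgroup $K$. Let $U\supset K$ be the compact adjoint group with Lie algebra $\mathfrak k\oplus\sqrt{-1}\,\mathfrak p$. The van Est isomorphism identifies the algebras
\begin{align*}
H^*_c(G)=(\textstyle\bigwedge\mathfrak p_\bbC^*)^K=H^*(U/K).
\end{align*}
We use three known results.
\begin{itemize}
\item[(1)] The characteristic classes of the $K$-bundle $U\to U/K$ correspond to classes of $G$ with bounded continuous representatives \cite{Gro82,Buc07,HO12}.
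\item[(2)] The kernel of $H^*(U/K)\to H^*(U)$ is the ideal generated by the characteristic classes of positive degree. The image is generated by the primitive classes $x$ with $\vartheta^*x=-x$. This is Cartan's theorem on symmetric pairs \cite[Chs.~X, XI]{GHV76}.
\item[(3)] The primitive classes of $U$ are spanned by the bi-invariant forms $\Tr\bigl((\rho(u^{-1}du))^{2n-1}\bigr)$, where $n\geq2$ and $\rho$ is a finite-dimensional representation of $\mathfrak g_\bbC$. Indeed, the invariant polynomials are spanned by the functions $\Tr\rho(\cdot)^n$, and transgression maps them onto the primitive classes \cite[Ch.~VI]{GHV76}.
\end{itemize}

Define $q:U/K\to U$ by $q(uK)=u\vartheta(u)^{-1}$. For a primitive class $x$, the pullback of $q^*x$ to $U$ is $x-\vartheta^*x$. By (2) and induction on the degree, $H^*(U/K)$ is generated by the characteristic classes and the classes $q^*x$. As an invariant form, $q^*x$ is a multiple of the restriction of $x$ to $\mathfrak p_\bbC$.

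Let $x$ be one of the forms in (3). Choose a Hermitian metric for which $\rho(\mathfrak k)$ is skew-Hermitian and $\rho(\mathfrak p)$ is Hermitian. Then $\rho$ integrates to a finite cover of $G$, and it gives an equivariant map $G/K\to\calH_N$. The pullback of $\omega_n$ is a nonzero scalar times $x|_{\mathfrak p}$. The pullback of $c_n$ is a $G$-invariant continuous cocycle on $(G/K)^{2n}$, and it is bounded by Theorem \ref{thm:bounded}. Together with (1), this shows that all the generators are bounded.
\end{proof}

\subsection{Rigidity and the classes of seminorm zero}
We now extend the argument of Theorem \ref{thm:reduce}. Write $\GL=\bigcup_N\GL_N$. We need the following facts.
\begin{itemize}
\item[(S1)] For an infinite field $F$ and $N\geq j$, the map $H_j(\GL_N(F))\to H_j(\GL(F))$ is bijective \cite{Sus84}.
\item[(S2)] For a ring $A$, the algebra $H_*(\GL(A))$ is naturally the free graded commutative algebra on its primitive part $\bigoplus_{i\geq1}K_i(A)\otimes\bbR$. This is the Milnor--Moore theorem.
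\item[(S3)] Let $Y$ be a smooth connected affine complex curve. Let $J$ be the generalized Jacobian of its compactification, with reduced modulus at the boundary. For $u\in K_i(\calO(Y))$, the map $\sum n_QQ\mapsto\sum n_Qu(Q)$ on divisors of degree zero on $Y$ factors through $J(\bbC)$ \cite{Sus83}. This is Weil reciprocity.
\item[(S4)] For $i\geq1$ we have $K_{2i}(\overline\bbQ)\otimes\bbR=0$. For $n\geq2$, the Galois conjugates of $b_n$ separate the points of $K_{2n-1}(\overline\bbQ)\otimes\bbR$ \cite{Bor74,Bor77}.
\end{itemize}
Fix $N\geq j\geq1$. By (S1), we may give $H_j(\GL(\bbC))$ the seminorm of $H_j(\GL_N(\bbC))$.

\begin{prop}
\label{prop:rigid}
Let $Y$ be an irreducible affine complex variety, and let $z\in H_j(\GL(\calO(Y)))$. Then $\|z(Q)-z(O)\|=0$ for all $Q,O\in Y(\bbC)$.
\end{prop}
\begin{proof}
Join $Q$ and $O$ by an irreducible curve and normalize it. We may thus assume that $Y$ is as in (S3). By (S2), we have $z=\Phi(u_1,\dots,u_s)$ for a polynomial $\Phi$ of degree at most $j$ and classes $u_l\in K_*(\calO(Y))$. Using (S3), define
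\begin{align}
f(a)=\Phi\bigl(u_1(O)+u_1(a),\dots,u_s(O)+u_s(a)\bigr)\qquad(a\in J(\bbC)).
\end{align}
Then $f(0)=z(O)$ and $f(Q-O)=z(Q)$. For all $a,b$, the function $m\mapsto f(a+mb)$ is a polynomial of degree at most $j$. We may assume that $g=\dim J>0$.

We claim that $\|f\|$ is bounded. The map $Y^g\to J$ sending $(Q_i)$ to $\sum_i(Q_i-O)$ is dominant. Its composite with $f$ is the evaluation of a class in $H_j(\GL(\calO(Y^g)))$, obtained by substituting $u_l(O)+\sum_i(\mathrm{pr}_i^*u_l-u_l(O))$ in $\Phi$. By (S1), over the function field of $Y^g$ this class is represented by a cycle in $\GL_N$. That cycle, and the homology relating it to the given class, are defined over a dense affine open subset. Evaluation does not increase the $\ell^1$-norm of the cycle. Hence $\|f\|$ is bounded on a dense open subset $J'\subset J$.

Since $J$ is a semiabelian variety, multiplication by a positive integer is surjective. For any $a$ we can therefore choose $b$ with $a+mb\in J'$ for $1\leq m\leq j+1$. The claim follows from the relation
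\begin{align*}
\sum_{m=0}^{j+1}(-1)^m\binom{j+1}mf(a+mb)=0.
\end{align*}

Modulo classes of seminorm zero, $m\mapsto f(m(Q-O))$ is now a bounded polynomial with values in a normed space. So it is constant.
\end{proof}

We arrive at the third main theorem.

\begin{thm}
\label{thm:null}
Let $N\geq j\geq1$ and $z\in H_j(\GL_N(\bbC))$.

(a). There is a class $z_0\in H_j(\GL_N(\overline\bbQ))$ with $\|z-z_0\|=0$.

(b). We have $\|z\|=0$ if and only if $z$ is annihilated by all products
\begin{align}
\label{eq:products}
\sigma_1^*b_{n_1}\cup\dots\cup\sigma_r^*b_{n_r}\qquad(n_i\geq2,\ \sigma_i\in\mathrm{Aut}(\bbC))
\end{align}
of degree $j$.
\end{thm}
\begin{proof}
(a). The class $z$ is defined over a finitely generated $\overline\bbQ$-subalgebra $A\subset\bbC$. The variety $Y=\operatorname{Spec}(A\otimes_{\overline\bbQ}\bbC)$ is irreducible. Apply Proposition \ref{prop:rigid} to the point given by the inclusion $A\subset\bbC$ and to any $\overline\bbQ$-point.

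(b). The products \eqref{eq:products} are bounded by Theorem \ref{thm:bounded}, so the condition is necessary. Conversely, suppose that it holds for $z$. Then it also holds for $z_0$.

The classes $\sigma^*b_n$ are primitive. By (S2) and (S4), the common kernel of their products on $H_*(\GL(\overline\bbQ))$ is the ideal generated by $K_1(\overline\bbQ)$. Hence $z_0$ is a sum of classes $\{a\}\cdot y$, with $a\in\overline\bbQ{}^\times$ and $y\in H_{j-1}(\GL(\overline\bbQ))$. The class $\{t\}\cdot y$ over $\bbC[t,t^{-1}]$ takes this value at $t=a$, and it vanishes at $t=1$. Proposition \ref{prop:rigid} gives $\|\{a\}\cdot y\|=0$. Therefore $\|z\|=0$.
\end{proof}

\begin{rem}
By (a), a bounded class in $H^j(\GL_N(\bbC);\bbR)$ with $N\geq j$ is determined by its restriction to $\GL_N(\overline\bbQ)$. By Proposition \ref{prop:rigid}, its pullback by a representation of a finitely generated group is constant on each connected component of the representation variety. No continuity of the class is required.
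\end{rem}

\section{Examples}

\subsection{Elliptic curves}
Let $X$ be a complex elliptic curve with origin $o$, and let $\mu_m$ be multiplication by $m$. Let $\xi$ be a cycle over $\bbC(X)$, normalized by $\xi(o)=0$. Lemma \ref{lem:Abel} gives $\mu_m^*\xi\equiv m\xi$. So $R=2\xi-\mu_2^*\xi$ is a finite combination of pentagons, and this one combination generates the whole reduction:
\begin{align}
\xi=\sum_{j=0}^\infty2^{-j-1}\mu_{2^j}^*R.
\end{align}
Taking $m=-1$ shows that an even cycle with $\xi(o)=0$ is reducible by finitely many pentagons.

\subsection{Periodic orbits of mutations}
Let $B=(b_{ij})$ be an exchange matrix, and let $\delta_i$ be positive integers such that $(\delta_jb_{ij})$ is skew-symmetric. For a cluster $(x_i)$ put $\hat y_k=\prod_ix_i^{b_{ik}}$. Mutation at $k$ changes $\frac12\sum_{i,j}\delta_jb_{ij}\,x_i\wedge x_j$ by $-\delta_k\,\hat y_k\wedge(1+\hat y_k)$; see \cite[\S6]{FG09}.

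Suppose that a sequence of mutations at $k_1,\dots,k_l$ returns $B$ to itself. Let $V$ be an irreducible subvariety of the initial torus on which all intermediate cluster variables are nonzero and the final cluster equals the initial one. Write $\hat y(t)$ for the variable $\hat y_{k_t}$ just before the $t$th mutation. Summing the changes shows that
\begin{align}
\sum_{t=1}^l\delta_{k_t}[-\hat y(t)]
\end{align}
is a cycle over $\bbC(V)$. If $V$ is open in the torus, this is the cycle of a period, as in \cite{Nak11}. Otherwise the sequence need not be a period, and $V$ need not be rational, so neither \cite{Nak21} nor \cite{dJ20} applies in general. By Corollary \ref{cor:DI}, the associated DI is infinitely reducible in every case.

\subsection{Hyperbolic polyhedra}
The scissors congruence group of hyperbolic $3$-space is $\calP(\bbC)$ modulo the elements $[x]+[\bar x]$. The class $[x]$ corresponds to an ideal tetrahedron, and the kernel of the Dehn invariant is the image of $\calB(\bbC)$ \cite[Ch.~8]{Dup01}.

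Let $\Delta$ and $\Delta'$ be polyhedra with equal Dehn invariants. Represent their difference by $\xi\in\calB(\bbC)$ with $\bar\xi=-\xi$. Let $t(m)$ be the least number of ideal tetrahedra, taken with signs, whose sum is $m[\Delta]-m[\Delta']$. The function $t$ is subadditive, and the projection $\eta\mapsto(\eta-\bar\eta)/2$ does not increase the seminorm. Hence $t(m)/m$ tends to $\|\xi\|$, and Theorem \ref{thm:norm} gives
\begin{align}
\lim_{m\to\infty}\frac{t(m)}m=\frac1{v_3}\max_{\sigma\in\mathrm{Aut}(\bbC)}|D(\sigma\xi)|.
\end{align}
If all the conjugate volumes $D(\sigma\xi)$ vanish, then $\xi_0\equiv0$, and Theorem \ref{thm:reduce} (a) shows that $t(m)$ is bounded. In that case $m$ copies of $\Delta$ and $m$ copies of $\Delta'$ differ, up to scissors congruence, by a number of tetrahedra bounded independently of $m$.

\end{document}
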